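\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}

\title{\large\bf MOMENTS OF THE ERD\H{O}S--HOOLEY $\Delta$-FUNCTION AND A POISSON--DIRICHLET ENTIRE FUNCTION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain an asymptotic formula for $\sum_{n\le x}\Delta(n)^t$ for every real $t>1$, where $\Delta$ is the Erd\H{o}s--Hooley function, and for weighted moments throughout the supercritical regime. The leading coefficient is expressed through a random entire function built from the Poisson--Dirichlet distribution. At the critical value $t=1$ we lower the exponent of $\log\log x$ in the upper bound from $5/2$ to $1.5425$. We also lower the exponent in the upper bound for the normal order from $0.6103$ to $0.5425$. The method adapts the one introduced by Assiotis and Najnudel for supercritical moments of the C$\beta$E field.
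\end{abstract}

\tableofcontents

\section{Introduction}

This paper treats two questions on the concentration of the divisors of an integer. Theorem \ref{Thm1} gives the asymptotics of all supercritical moments of the Erd\H{o}s--Hooley $\Delta$-function. Theorem \ref{Thm2} gives new upper bounds for its average and normal orders. Both come from a single estimate, Theorem \ref{MainBound}, and from a strategy that Assiotis and Najnudel \cite{AN} devised for characteristic polynomials of random matrices. We first review the two questions.

\subsection{Moments of the $\Delta$-function}

Write $\tau(n)$ for the number of divisors of $n$ and $\omega(n)$ for the number of its distinct prime factors.

\begin{defn}
For $n\in\mathbb N$ and $t,z>0$, let
\[
\Delta(n)=\max_{u\in\mathbb R}\#\{d\mid n:\ \e^u<d\le \e^{u+1}\},\qquad
\mathsf S_{t,z}(x)=\sum_{n\le x}z^{\omega(n)}\Delta(n)^t .
\]
Throughout the paper, $L=\log x$, $\theta=2^tz$ and $\kappa=\theta-z-t$.
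\end{defn}

The function $\Delta$ was introduced by Erd\H{o}s. Hooley \cite{Hooley} showed that its mean values have applications to Waring's problem and to Diophantine approximation; see \cite{Divisors} for an account. By the pigeonhole principle, $\Delta(n)\ge\max\{1,\tau(n)/(1+\log n)\}$. Hence
\begin{equation}\label{Trivial}
\mathsf S_{t,z}(x)\gg xL^{z-1}+xL^{\theta-t-1},
\end{equation}
and the sign of $\kappa$ decides which term is larger. For $z=1$, we have $\kappa>0$ exactly when $t>1$.

$\bullet$ \textbf{The subcritical and critical regimes.} When $\kappa\le0$, the second term in \eqref{Trivial} gives no gain over the first. The main case is $z=1$, $t\le1$, which we discuss in the next subsection.

$\bullet$ \textbf{The supercritical regime.} When $\kappa>0$, the second term dominates. Far from the threshold, a matching upper bound can be derived from Hooley's inequality
\begin{equation}\label{HooleyIneq}
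\Delta(n)\ll\int_0^1|\tau(n;y)|\,\dd y,\qquad \tau(n;y)=\sum_{d\mid n}d^{-\ii y}.
\end{equation}
This inequality cannot reach the threshold. At $t=1$, for example, it loses a power of $L$ for all $z<\pi/(2\pi-4)=1.37\ldots$, whereas the threshold is $z=1$. For $t\ge1$, work of Hall and Tenenbaum \cite{HT86,Ten85,Ten86,Divisors} shows that \eqref{Trivial} is sharp up to a factor $L^{o(1)}$. More recently, de la Bret\`eche and Tenenbaum \cite{BTmom} have obtained bounds in which the loss is a power of $\log L$. This leaves the following problem.

\begin{problem}\label{Problem}
For $\kappa>0$, is $xL^{\theta-t-1}$ the true order of $\mathsf S_{t,z}(x)$? Does the ratio converge, and to what?
\end{problem}

To our knowledge the order was not known near the threshold, and no asymptotic formula was known for any moment of $\Delta$. Theorem \ref{Thm1} solves Problem \ref{Problem} for all $t,z>0$ with $\kappa>0$.

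\subsection{Average and normal orders}

Hooley \cite{Hooley} proved $\mathsf S_{1,1}(x)\ll xL^{4/\pi-1}$, and Hall and Tenenbaum \cite{HT82} proved $\mathsf S_{1,1}(x)\gg x\log\log x$. Koukoulopoulos and Tao \cite{KT} were the first to obtain an upper bound of the form $x(\log\log x)^c$, with $c=11/4$. The best exponent known to us is $c=5/2$, due to de la Bret\`eche and Tenenbaum \cite{BTnote}. Ford, Koukoulopoulos and Tao \cite{FKT} showed that $c\ge1.3533$ is necessary.

The normal order was studied by Maier and Tenenbaum \cite{MT85,MT09}. For almost all $n$ one has
\[
(\log\log n)^{0.3533}\le\Delta(n)\le(\log\log n)^{0.6103}.
\]
The lower bound is due to Ford, Green and Koukoulopoulos \cite{FGK}, who conjecture that their exponent $0.35332\ldots$ is the true one. The upper bound is due to de la Bret\`eche and Tenenbaum \cite{BTtwo}.

\subsection{Main results}

Let $(\mathsf V_j)_{j\ge1}$ have the Poisson--Dirichlet distribution $\mathrm{PD}(\theta)$. This is the law of the decreasing rearrangement of $\mathsf U_1,(1-\mathsf U_1)\mathsf U_2,(1-\mathsf U_1)(1-\mathsf U_2)\mathsf U_3,\dots$, where the $\mathsf U_j$ are independent with density $\theta(1-u)^{\theta-1}$ on $[0,1]$. Almost surely the $\mathsf V_j$ are distinct and sum to $1$.

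\begin{defn}
Define the random entire function
\[
\boldsymbol\xi_\theta(y)=\prod_{j\ge1}\frac{1+\e^{-\ii y\mathsf V_j}}{2}.
\]
It is the Fourier transform of a random probability measure $\boldsymbol\nu_\theta$ on $[0,1]$, namely the law, given $(\mathsf V_j)$, of $\sum_j\epsilon_j\mathsf V_j$ with $\epsilon_j$ independent and uniform on $\{0,1\}$.
\end{defn}

We show in Proposition \ref{Density} that for $\theta>1/\log2$ the measure $\boldsymbol\nu_\theta$ almost surely has a continuous density. We write $\mathsf M_\theta\ge1$ for the maximum of this density. Note that $\kappa>0$ implies $\theta>t/(1-2^{-t})>1/\log 2$.

\begin{thm}\label{Thm1}
Let $t,z>0$ satisfy $z(2^t-1)>t$. Then $\E[\mathsf M_\theta^t]<\infty$ and, as $x\to\infty$,
\[
\frac{1}{x(\log x)^{2^tz-t-1}}\sum_{n\le x}z^{\omega(n)}\Delta(n)^t\longrightarrow\mathcal A_{t,z}\,\E\big[\mathsf M_\theta^{\,t}\big],
\]
where
\[
\mathcal A_{t,z}=\frac1{\Gamma(\theta)}\prod_p\Big(1-\frac1p\Big)^\theta\Big(1+z\sum_{k\ge1}\frac{(k+1)^t}{p^k}\Big).
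\]
Moreover, if $n\le x$ is drawn with probability proportional to $z^{\omega(n)}\tau(n)^t$, then $\Delta(n)\log x/\tau(n)$ converges in distribution to $\mathsf M_\theta$.
\end{thm}

For $z=1$ the theorem covers every real $t>1$. For instance,
\[
\sum_{n\le x}\Delta(n)^2\sim\pi^{-2}\,\E[\mathsf M_4^2]\;x\log x .
\]
The range $t>1$ is optimal: the formula fails for $\kappa<0$ by \eqref{Trivial}, and at $t=z=1$ by \cite{HT82}. We have no closed form for $\E[\mathsf M_\theta^t]$.

The second result concerns the remaining moments when $z=1$. Put
\[
\gamma=\frac{\log2}{-\log(1-1/\log4)}=0.5424\ldots
\]

\begin{thm}\label{Thm2}
For every $\varepsilon>0$ and $0<t<1$ we have, for $x\ge100$,
\[
\sum_{n\le x}\Delta(n)\ll_\varepsilon x(\log\log x)^{1+\gamma+\varepsilon},\qquad
\sum_{n\le x}\Delta(n)^t\ll_{t,\varepsilon}x(\log\log x)^{t\gamma+\varepsilon}.
\]
\end{thm}

Markov's inequality with $t=1/2$ gives the following.

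\begin{cor}
For every $\varepsilon>0$, almost all $n$ satisfy $\Delta(n)\le(\log\log n)^{\gamma+\varepsilon}$.
\end{cor}

We do not claim that $\gamma$ is optimal. The exact exponents for $t\le1$ remain open.

\subsection{On the proof}

To find the supercritical moments of the partition function of the C$\beta$E field, Assiotis and Najnudel \cite{AN} proceed in three steps. They change measure by a power of the characteristic polynomial at one point. Under the new measure, the polynomial divided by its value at that point converges to a random entire function. A bound that is uniform in the degree and in the variable, proved one scale at a time, then gives convergence of moments up to the threshold.

We follow these steps with $\tau(n;y)$ in place of the characteristic polynomial. The distinguished point is $y=0$, so the change of measure is by $\tau(n)^t$. The normalised function $\tau(n;y/L)/\tau(n)$ then converges to $\boldsymbol\xi_\theta(y)$, which takes the place of the Hua--Pickrell stochastic zeta function.

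The third step needs a different estimate, because taking absolute values as in \eqref{HooleyIneq} loses too much. We split the divisor measure into dyadic frequency bands, as is often done for Bernoulli convolutions \cite{PS}. Theorem \ref{MainBound} bounds each band with a power saving, uniformly in its frequency. Its proof uses the $L^q$ norms of Maier and Tenenbaum \cite{MT85} and the differential inequality method of \cite{Ten85,HT86}. That oscillating divisor sums exhibit square-root cancellation in this method was shown by de la Bret\`eche and Tenenbaum \cite{BTosc} for sums twisted by a character or by the M\"obius function. What is new here is the uniformity in the band. The power saving lets us keep $q$ fixed, so that no power of $\log L$ is lost.

At $t=z=1$ there are about $\log\log x$ bands, and our bound is the same for each. This mirrors the sum over scales in the lower bound of \cite{FKT}. To bound one band we add the primes in increasing order, as in \cite{MT09,BTtwo}, but we follow the sizes of level sets instead of moments. Theorem \ref{MainBound} controls the exceptional events.

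\section{Proofs of main results}

Everything is proved in this section apart from Theorem \ref{MainBound}, which is the subject of Section \ref{SecBound}.

We write $\widehat\varphi(y)=\int\varphi(u)\e^{-\ii yu}\dd u$ and $\varphi_h(u)=h^{-1}\varphi(u/h)$. Let $\mu_n=\sum_{d\mid n}\delta_{\log d}$, so that $\widehat\mu_n(y)=\tau(n;y)$ and $\Delta(n)=\sup(\mu_n*\mathbf 1_{[0,1)})$. For coprime $m,n$ we have $\mu_{mn}=\mu_m*\mu_n$, and therefore
\begin{equation}\label{Submult}
\|\mu_{mn}*\varphi\|_q\le\tau(n)\|\mu_m*\varphi\|_q,\qquad 1\le q\le\infty.
\end{equation}

\begin{defn}
Let $w(n)=z^{\omega(n)}\tau(n)^t$ and $W(x)=\sum_{n\le x}w(n)$. Under $\PP_x$, the random integer $\mathsf N$ equals $n\le x$ with probability $w(n)/W(x)$. Set
\[
\boldsymbol\nu^{(x)}=\frac1{\tau(\mathsf N)}\sum_{d\mid\mathsf N}\delta_{(\log d)/L},\qquad \mathsf Y_x=\frac{L\,\Delta(\mathsf N)}{\tau(\mathsf N)}.
\]
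\end{defn}

The change of measure is the exact identity
\begin{equation}\label{Tilt}
\mathsf S_{t,z}(x)=W(x)L^{-t}\,\E_x[\mathsf Y_x^t].
\end{equation}
The weight $w$ is multiplicative, with $w(p)=\theta$ and $w(p^k)$ of polynomial growth in $k$. We use two known facts about such weights. The first follows from the Selberg--Delange method \cite[Chapter II.5]{TenBook}. The second is a case of a theorem of Elboim and Gorodetsky \cite{EG}.

\begin{lem}\label{Known}
As $x\to\infty$, we have $W(x)\sim\mathcal A_{t,z}\,xL^{\theta-1}$. If $\mathsf p_1\ge\mathsf p_2\ge\cdots$ are the prime factors of $\mathsf N$ with multiplicity, followed by ones, then $(L^{-1}\log\mathsf p_j)_{j\ge1}$ converges to $\mathrm{PD}(\theta)$ in finite-dimensional distributions.
\end{lem}

\begin{prop}\label{WeakConv}
As $x\to\infty$, $\boldsymbol\nu^{(x)}$ converges in distribution to $\boldsymbol\nu_\theta$ in the space of probability measures on $[0,1]$ with the Wasserstein distance.
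\end{prop}

\begin{proof}
Fix $k$ and put $v_j=L^{-1}\log\mathsf p_j$. By Lemma \ref{Known}, $v_1>\dots>v_{k+1}$ with probability tending to one. On this event $\boldsymbol\nu^{(x)}$ is the convolution of the $k$ measures $\frac12(\delta_0+\delta_{v_j})$, $j\le k$, with a probability measure on $[0,1-\sum_{j\le k}v_j]$. So it is within $1-\sum_{j\le k}v_j$ of the convolution of those $k$ measures. The same holds for $\boldsymbol\nu_\theta$ with $\mathsf V_j$ in place of $v_j$. Let $x\to\infty$ and then $k\to\infty$.
\end{proof}

Fix an even real Schwartz function $\chi$ with $\widehat\chi=1$ on $[-1,1]$ and $\widehat\chi=0$ outside $[-2,2]$. Put $\psi=\chi-\chi_2$. Then $\psi_h=\chi_h-\chi_{2h}$, and its Fourier transform is supported in
\[
\Omega_h=\{y:\ 1/(2h)\le|y|\le2/h\}.
\]
Let $\mathcal N_h$ be the set of squarefree integers, including $1$, with no prime factor $p\le \e^h$. The central estimate of the paper is the following.

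\begin{thm}\label{MainBound}
Let $t,z>0$ and $0<h_0\le1$. Put $b=z\max\{2^{t/2},2^{t-1}\}$ and let $a>\max\{z,b-t/2\}$. Then, for $h\ge h_0$ and $0<\sigma\le1/h$,
\[
\sum_{m\in\mathcal N_h}\frac{z^{\omega(m)}\|\mu_m*\psi_h\|_\infty^t}{m^{1+\sigma}}\le C\,h^{-t}(\sigma h)^{-a},
\]
where $C$ depends on $t,z,a,h_0$ but not on $h$ or $\sigma$.
\end{thm}

In what follows, implied constants may depend on $t,z,h_0$. A standard argument passes from logarithmic averages to ordinary ones.

\begin{lem}\label{Transfer}
Let $h\ge h_0$, $x\ge2$ and $G(n)=z^{\omega(n)}\|\mu_n*\psi_h\|_\infty^t$. Then
\[
\sum_{n\le x}G(n)\ll\frac{x\,h^\theta}{L}\sum_{m\in\mathcal N_h,\ m\le x}\frac{G(m)}m .
\]
\end{lem}

\begin{proof}
By \eqref{Submult}, $G(mn)\le w(n)G(m)$ for coprime $m,n$. Since $L\le x/n+\sum_{p^k\|n}\log p^k$, Chebyshev's bound gives
\[
L\sum_{n\le x}G(n)\le\sum_{n\le x}G(n)\Big(\frac xn+\sum_{p^k\le x/n}w(p^k)\log p^k\Big)\ll x\sum_{n\le x}\frac{G(n)}n .
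\]
Write $n=mm'$, where $m$ is the product of the primes $p>\e^h$ with $p\,\|\,n$. Then $m\in\mathcal N_h$ and $G(n)\le w(m')G(m)$. The sum of $w(m')/m'$ over all possible $m'$ is at most
\[
\prod_{p\le \e^h}\Big(1+\sum_{k\ge1}\frac{w(p^k)}{p^k}\Big)\prod_{p>\e^h}\Big(1+\sum_{k\ge2}\frac{w(p^k)}{p^k}\Big)\ll h^\theta.\qedhere
\]
\end{proof}

\begin{cor}\label{TiltedBound}
If $\kappa>0$, then $\E_x\|\boldsymbol\nu^{(x)}*\psi_\ell\|_\infty^t\ll\ell^{\kappa/3}$ uniformly for $h_0/L\le\ell\le1$.
\end{cor}

\begin{proof}
We have $2b\le\theta+z$, because $2\cdot2^{t/2}\le2^t+1$. Hence $b-t/2\le\theta-t-\kappa/2$. Also $z=\theta-t-\kappa$. So $a=\theta-t-\kappa/3$ is allowed in Theorem \ref{MainBound}.

Take $h=\ell L$ and $\sigma=1/L$. With $G$ as in Lemma \ref{Transfer}, the expectation equals $L^tW(x)^{-1}\sum_{n\le x}G(n)$. Since $m^\sigma\le \e$ for $m\le x$, Lemmas \ref{Known} and \ref{Transfer} and Theorem \ref{MainBound} bound it by a constant times $L^{t-\theta}h^{\theta-t}\ell^{-a}=\ell^{\kappa/3}$.
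\end{proof}

For a random variable $X$ we write $[X]_t=(\E|X|^t)^{1/\max(t,1)}$. This satisfies the triangle inequality for every $t>0$.

\begin{prop}\label{Density}
Let $\theta>1/\log2$. Almost surely $\boldsymbol\nu_\theta$ has a continuous density $\mathsf f_\theta$. If $\theta(1-2^{-t})>t$, then $\E[\mathsf M_\theta^t]<\infty$ and
\[
\E\|\boldsymbol\nu_\theta*\chi_{2^{-J}}-\mathsf f_\theta\|_\infty^t\longrightarrow0\qquad(J\to\infty).
\]
\end{prop}

\begin{proof}
The condition $\theta(1-2^{-t})>t$ holds for all small $t>0$. It says that $\kappa>0$ for $z=2^{-t}\theta$. For fixed $\ell$, the map $\nu\mapsto\|\nu*\psi_\ell\|_\infty$ is bounded and Lipschitz. Proposition \ref{WeakConv} and Corollary \ref{TiltedBound} therefore give $\E\|\boldsymbol\nu_\theta*\psi_\ell\|_\infty^t\ll\ell^{\kappa/3}$ for all $0<\ell\le1$. Consequently
\[
\boldsymbol\nu_\theta*\chi_{2^{-J}}=\boldsymbol\nu_\theta*\chi+\sum_{j=1}^J\boldsymbol\nu_\theta*\psi_{2^{-j}}
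\]
converges in the uniform norm, almost surely and in $t$-th mean. The limit is continuous. It is the density of $\boldsymbol\nu_\theta$ because $\int\chi=1$.
\end{proof}

Next we compare $\Delta$ with its smoothed versions.

\begin{lem}\label{Sandwich}
Fix $0<\varepsilon\le1/2$ and an integer $J\ge0$. Put $h_0=\varepsilon/(4\pi)$ and $H=2^{-J}L$. Let $J'$ be the least integer with $2^{-J'}L\le2h_0$, so that $2^{-J'}L>h_0$. As $x\to\infty$, uniformly in $n$,
\[
\big|\Delta(n)-\sup(\mu_n*\chi_H)\big|\le\varepsilon\sup(\mu_n*\chi_H)+2\sum_{j=J+1}^{J'}\|\mu_n*\psi_{2^{-j}L}\|_\infty+o\Big(\frac{\tau(n)}L\Big).
\]
\end{lem}

\begin{proof}
By the construction of Beurling and Selberg \cite{Vaaler}, there are continuous integrable functions $\varphi^-\le\mathbf 1_{[0,1)}\le\varphi^+$ with $\int\varphi^\pm=1\pm\varepsilon$ whose Fourier transforms vanish outside $[-2\pi/\varepsilon,2\pi/\varepsilon]$. In particular $\|\varphi^\pm\|_1\le2$, and for large $x$
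\[
\varphi^\pm=\varphi^\pm*\chi_{2^{-J'}L}=\varphi^\pm*\chi_H+\sum_{j=J+1}^{J'}\varphi^\pm*\psi_{2^{-j}L}.
\]
By dominated convergence, $\|\varphi^\pm*\chi_H-(1\pm\varepsilon)\chi_H\|_\infty=o(1/H)$. Now convolve with $\mu_n$ and use $\sup(\mu_n*\varphi^-)\le\Delta(n)\le\sup(\mu_n*\varphi^+)$.
\end{proof}

We turn to the intermediate results for Theorem \ref{Thm2}. Select each prime $p$ independently with probability $1/(p+1)$. Given $h\ge h_0$ and integers $i\ge1$, $r\ge0$, define
\[
\mathcal P_i=\{p:\ \e^{i-1}<h^{-1}\log p\le \e^i\},\qquad v_p=\lfloor h^{-1}\log p\rfloor.
\]
Let $\mathsf K_i$ be the number of selected primes in $\mathcal P_i$. Let $\mathsf n_r$ be the product of the selected primes in $\mathcal P_1\cup\dots\cup\mathcal P_r$, and put
\[
\mathsf G_r(u)=\sum_{d\mid\mathsf n_r}\psi\Big(u-\frac{\log d}h\Big),\qquad\text{so that}\qquad\|\mathsf G_r\|_\infty=h\|\mu_{\mathsf n_r}*\psi_h\|_\infty .
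\]
All estimates below are uniform in $h\ge h_0$. By Mertens' theorem, every squarefree $m$ composed of primes in $\mathcal P_1\cup\dots\cup\mathcal P_r$ satisfies
\begin{equation}\label{Model}
\PP(\mathsf n_r=m)\asymp \e^{-r}/m .
\end{equation}
The sum $\mathsf K_{i'}+\dots+\mathsf K_i$ has mean $i-i'+1+O(1)$. So by Chernoff's bound, for each $\delta>0$ there is $c>0$ with
\begin{equation}\label{Chernoff}
\PP\big(\mathsf K_{i'}+\dots+\mathsf K_i>i-i'+1+\delta i\big)\ll_\delta \e^{-ci},\qquad1\le i'\le i .
\end{equation}
Finally, Chebyshev's bound gives, for every integer $v$,
\begin{equation}\label{Cheb}
\sum_{p\in\mathcal P_i,\ v_p=v}\frac1p\ll \e^{-i}.
\end{equation}

\begin{lem}\label{Crude}
For every $\eta>0$, we have $(\E\|\mathsf G_r\|_\infty^{3/2})^{2/3}\ll_\eta \e^{\eta r}$.
\end{lem}

\begin{proof}
Let $\sigma=\e^{-r}/h$. For $t=2$ and $z=1$, Theorem \ref{MainBound} allows any $a>1$. Together with \eqref{Model}, this gives $\E[\|\mathsf G_r\|_\infty^2\mathsf n_r^{-\sigma}]\ll \e^{(a-1)r}$. Moreover
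\[
\E[\mathsf n_r^{3\sigma}]\le\exp\Big(\sum_{\log p\le1/\sigma}\frac{p^{3\sigma}-1}{p}\Big)\ll1 .
\]
By H\"older's inequality, $\E\|\mathsf G_r\|_\infty^{3/2}\le\E[\|\mathsf G_r\|_\infty^2\mathsf n_r^{-\sigma}]^{3/4}\,\E[\mathsf n_r^{3\sigma}]^{1/4}$. Take $a=1+2\eta$.
\end{proof}

For $0<\delta\le1/30$, define $\rho\in(0,1)$ and $\alpha>1$ by
\[
\rho=2-\frac1{\log2}+11\delta,\qquad 2^{\alpha-1}=\frac1\rho .
\]
Then $1/\alpha\to\gamma$ as $\delta\to0$. The next proposition shows that a sparse set cannot pile up quickly under the random shifts $v_p$.

\begin{prop}\label{Levels}
Let $0<\delta\le1/30$, let $1\le r\le S$ be integers, and let $A\subset\mathbb Z$ satisfy $\#A\le2^{(1+3\delta)r}$. Define
\[
\mathsf F(u)=\sum_I\mathbf 1_A\Big(u-\sum_{p\in I}v_p\Big),\qquad u\in\mathbb Z,
\]
where $I$ runs over all sets of selected primes in $\mathcal P_{r+1}\cup\dots\cup\mathcal P_S$. There is $c=c(\delta)>0$ such that
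\[
\PP\big(\max\mathsf F>(2S)^{1/\alpha}\big)\ll_\delta \e^{-cr}.
\]
\end{prop}

\begin{proof}
We may assume that $r$ is large in terms of $\delta$. Start from $\mathbf 1_A$ and treat the primes of $\mathcal P_{r+1}\cup\dots\cup\mathcal P_S$ in increasing order, replacing the current function $F$ by $F+F(\cdot-v_p)$ when $p$ is selected. Let $\mathsf F_{p-}$ and $\mathsf F_p$ be the functions just before and just after $p$ is treated. They are nondecreasing in $p$, and the last one is $\mathsf F$.

Call $F$ \emph{$i$-admissible} if
\[
\#\{F\ge\lambda\}\le2^{(1+5\delta)i-\lambda^\alpha}\quad\text{for all integers }\lambda\ge1 .
\]
This implies $\max F\le(2i)^{1/\alpha}\le2i$. The function $\mathbf 1_A$ is $r$-admissible. Let $\mathsf p^*$ be the first prime $p$ such that $\mathsf F_p$ is not $i$-admissible, where $i$ is the index with $p\in\mathcal P_i$. Put $\mathsf p^*=\infty$ if there is no such prime. It suffices to show that $\PP(\mathsf p^*<\infty)\ll \e^{-cr}$.

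For integers $\lambda_1,\lambda_2\ge1$, put
\[
\mathsf Z_p(\lambda_1,\lambda_2)=\#\{u:\ \mathsf F_{p-}(u)\ge\lambda_1,\ \mathsf F_{p-}(u-v_p)\ge\lambda_2\}.
\]
If $p$ is selected, then
\begin{equation}\label{LevelRec}
\#\{\mathsf F_p\ge\lambda\}\le2\,\#\{\mathsf F_{p-}\ge\lambda\}+\sum_{\lambda_1+\lambda_2=\lambda}\mathsf Z_p(\lambda_1,\lambda_2).
\end{equation}
Let $\mathsf X_i(\lambda_1,\lambda_2)$ be the sum of $\mathsf Z_p(\lambda_1,\lambda_2)$ over the selected $p\in\mathcal P_i$ with $p\le\mathsf p^*$. For these $p$ the function $\mathsf F_{p-}$ is $i$-admissible, so $\mathsf X_i(\lambda_1,\lambda_2)=0$ unless $\lambda_1,\lambda_2\le2i$.

Both $\mathsf Z_p$ and the event $\{p\le\mathsf p^*\}$ depend only on the selection of primes smaller than $p$. Hence
\[
\E\,\mathsf X_i(\lambda_1,\lambda_2)=\E\sum_{p\in\mathcal P_i,\ p\le\mathsf p^*}\frac{\mathsf Z_p(\lambda_1,\lambda_2)}{p+1}.
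\]
Every $\mathsf F_{p-}$ in this sum is at most the last one, which is $i$-admissible. Summing over pairs of points in two level sets of that last function, and using \eqref{Cheb}, we find
\[
\E\,\mathsf X_i(\lambda_1,\lambda_2)\ll \e^{-i}\,2^{2(1+5\delta)i-\lambda_1^\alpha-\lambda_2^\alpha}=2^{(\rho-\delta)i-\lambda_1^\alpha-\lambda_2^\alpha}.
\]
By convexity, $\lambda_1^\alpha+\lambda_2^\alpha\ge\rho\lambda^\alpha$ with $\lambda=\lambda_1+\lambda_2$. By Markov's inequality, outside an event of probability $\ll\sum_{i>r}i^22^{-\delta i}$ we have
\[
\mathsf X_i(\lambda_1,\lambda_2)\le2^{\rho(i-\lambda^\alpha)}\quad\text{for all }i>r\text{ and all }\lambda_1,\lambda_2 .
\]
The left side is an integer, so it vanishes if $i<\lambda^\alpha$. If $i\ge\lambda^\alpha$ we use $\rho<1$. In both cases
\begin{equation}\label{Creation}
\mathsf X_i(\lambda_1,\lambda_2)\le2^{i-\lambda^\alpha}.
\end{equation}
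By \eqref{Chernoff}, after discarding another event of probability $\ll \e^{-cr}$, we also have $\mathsf K_{i'}+\dots+\mathsf K_i\le i-i'+1+\delta i$ whenever $r<i'\le i$.

Suppose that, on the remaining event, $\mathsf p^*\in\mathcal P_i$ for some $i$. Iterating \eqref{LevelRec} gives
\[
\#\{\mathsf F_{\mathsf p^*}\ge1\}\le2^{i-r+\delta i}\,\#A\le2^{(1+4\delta)i}.
\]
For $\lambda\ge2$ it gives, by \eqref{Creation},
\[
\#\{\mathsf F_{\mathsf p^*}\ge\lambda\}\le\sum_{i'=r+1}^i2^{i-i'+1+\delta i}\cdot2i\cdot2^{i'-\lambda^\alpha}\le4i^2\,2^{(1+\delta)i-\lambda^\alpha}.
\]
As $i>r$ is large, $\mathsf F_{\mathsf p^*}$ is $i$-admissible. This is a contradiction.
\end{proof}

\begin{prop}\label{OneBand}
For every $\varepsilon>0$ and all integers $S\ge0$, we have $\E\|\mathsf G_S\|_\infty\ll_\varepsilon(1+S)^{\gamma+\varepsilon}$.
\end{prop}

\begin{proof}
Fix $\delta$ with $1/\alpha\le\gamma+\varepsilon/2$. By Lemma \ref{Crude} we may assume that $S$ is large. Let $r_0$ be the least integer with $2^{\delta r_0}\ge5S$, so that $r_0\le S$. For $r_0\le r\le S$, consider the event
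\[
\mathcal E_r=\big\{\|\mathsf G_S\|_\infty\le CS^{1/\alpha}(1+\|\mathsf G_r\|_\infty)\big\}.
\]
We claim that $\PP(\mathcal E_r^c)\ll \e^{-cr}$ for suitable constants $C\ge1$ and $c>0$ depending on $\delta$.

By \eqref{Chernoff} we may assume that $\omega(\mathsf n_r)\le(1+\delta)r$ and $\omega(\mathsf n_S)\le2S$. Put $u_d=h^{-1}\log d$ for $d\mid\mathsf n_r$. Let $A$ be the set of integers within distance $2^{\delta r+1}$ of some $u_d$. Then $\#A\le2^{(1+3\delta)r}$. The set $A$ depends only on $\mathsf n_r$. Applying Proposition \ref{Levels} conditionally on $\mathsf n_r$, we may also assume that $\max\mathsf F\le(2S)^{1/\alpha}$.

With $I$ as in that proposition and $s_I=\sum_{p\in I}h^{-1}\log p$, we have
\[
\mathsf G_S(u)=\sum_I\mathsf G_r(u-s_I).
\]
The numbers $u-s_I$ and $\lfloor u\rfloor-\sum_{p\in I}v_p$ differ by at most $2S+1\le2^{\delta r}$. So for each real $u$, there are at most $\max\mathsf F$ sets $I$ for which $u-s_I$ lies within $2^{\delta r}$ of some $u_d$. These sets contribute at most $\|\mathsf G_r\|_\infty\max\mathsf F$.

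Taking $d=1$ in the same statement shows that a unit interval contains $s_I$ for at most $\max\mathsf F$ sets $I$. The remaining sets therefore contribute
\[
\ll\tau(\mathsf n_r)\max\mathsf F\sum_{k\ge2^{\delta r}-1}\ \sup_{|v|\ge k}|\psi(v)|\ll_\delta\max\mathsf F,
\]
since $\tau(\mathsf n_r)\le2^{(1+\delta)r}$ and $\psi$ is a Schwartz function. This proves the claim.

The event $\mathcal E_S$ always holds. Let $\mathsf r$ be the least $r\ge r_0$ for which $\mathcal E_r$ holds. For $r>r_0$, the event $\{\mathsf r=r\}$ is contained in $\mathcal E_{r-1}^c$. By H\"older's inequality and Lemma \ref{Crude}, for any $0<\eta<c/3$,
\begin{align*}
\E\|\mathsf G_S\|_\infty&\le CS^{1/\alpha}\sum_{r=r_0}^S\E\big[(1+\|\mathsf G_r\|_\infty)\mathbf 1_{\mathsf r=r}\big]\\
&\ll_{\delta,\eta}S^{1/\alpha}\Big(\e^{\eta r_0}+\sum_{r>r_0}\e^{\eta r-cr/3}\Big).
\end{align*}
Since $r_0\ll_\delta\log S$, we can choose $\eta$ so that $\e^{\eta r_0}\ll S^{\varepsilon/2}$.
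\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Fix $\varepsilon$ and $J$ as in Lemma \ref{Sandwich}, and put
\[
\mathsf X_{x,J}=\sup\big(\boldsymbol\nu^{(x)}*\chi_{2^{-J}}\big),\qquad \mathsf T_{x,J}=\sum_{j=J+1}^{J'}\|\boldsymbol\nu^{(x)}*\psi_{2^{-j}}\|_\infty .
\]
Multiplying the inequality of that lemma by $L/\tau(\mathsf N)$ gives
\[
|\mathsf Y_x-\mathsf X_{x,J}|\le\varepsilon\mathsf X_{x,J}+2\mathsf T_{x,J}+o(1),
\]
where the $o(1)$ is deterministic. By Corollary \ref{TiltedBound}, $\E_x[\mathsf T_{x,J}^t]\ll_\varepsilon2^{-J\kappa/3}$.

For fixed $J$, the variable $\mathsf X_{x,J}$ is a bounded Lipschitz function of $\boldsymbol\nu^{(x)}$. By Proposition \ref{WeakConv} it converges, in distribution and with all its moments, to $\mathsf X_J=\sup(\boldsymbol\nu_\theta*\chi_{2^{-J}})$. By Proposition \ref{Density}, $[\mathsf X_J-\mathsf M_\theta]_t\to0$ as $J\to\infty$. Therefore
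\[
\limsup_{J\to\infty}\,\limsup_{x\to\infty}\,[\mathsf Y_x-\mathsf X_{x,J}]_t\le[\varepsilon\mathsf M_\theta]_t .
\]
As $\varepsilon$ is arbitrary, $\mathsf Y_x$ converges in distribution to $\mathsf M_\theta$, and $\E_x[\mathsf Y_x^t]\to\E[\mathsf M_\theta^t]$. The asymptotic formula now follows from \eqref{Tilt} and Lemma \ref{Known}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $z=1$ and $0<t\le1$. We may assume that $x$ is large. Use Lemma \ref{Sandwich} with $J=0$ and with its parameter $\varepsilon$ equal to $1/2$, so that $h_0=1/(8\pi)$. Since $t\le1$, we get
\begin{equation}\label{Bands}
\Delta(n)^t\ll\Big(\frac{\tau(n)}L\Big)^t+\sum_{j=1}^{J'}\|\mu_n*\psi_{2^{-j}L}\|_\infty^t .
\end{equation}
By Lemma \ref{Known}, the first term sums over $n\le x$ to $O(xL^{2^t-1-t})=O(x)$.

Let $h=2^{-j}L$ and $S=\lceil\log(L/h)\rceil$. Every $m\in\mathcal N_h$ with $m\le x$ is a possible value of $\mathsf n_S$. By Lemma \ref{Transfer}, \eqref{Model}, Jensen's inequality and Proposition \ref{OneBand},
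\begin{align*}
\sum_{n\le x}\|\mu_n*\psi_h\|_\infty^t&\ll\frac{xh^{2^t}}L\,\e^Sh^{-t}\,\E\|\mathsf G_S\|_\infty^t\\
&\ll_\varepsilon x\,h^{2^t-1-t}(\log\log x)^{t\gamma+\varepsilon}.
\end{align*}
For $t<1$ the exponent $2^t-1-t$ is negative, so the sum of $h^{2^t-1-t}$ over the bands in \eqref{Bands} is bounded. For $t=1$ the exponent is zero, and there are $J'\ll\log\log x$ bands.
\end{proof}

\section{Proof of the main bound}\label{SecBound}

Throughout this section $h\ge h_0$ and $0<\sigma\le1/h$. Constants may depend on $t,z,a,h_0$ and on the integer $q$ below, but not on $h$ or $\sigma$. We write $g_m=\mu_m*\psi_h$. This is a real Schwartz function with Fourier transform supported in $\Omega_h$. We begin with two sums over primes.

\begin{lem}\label{Primes}
For $y\in\Omega_h$,
\[
\sum_{p>\e^h}\frac1{p^{1+\sigma}}=\log\frac1{\sigma h}+O(1),\qquad\sum_{p>\e^h}\frac{\cos(y\log p)}{p^{1+\sigma}}\le O(1).
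\]
\end{lem}

\begin{proof}
For $|y|\le2/h$ we have $|p^{-\sigma-\ii y}-1|\le3h^{-1}\log p$. Mertens' estimates then give
\[
\sum_{p\le \e^h}p^{-1-\sigma-\ii y}=\log h+O(1).
\]
Also $\Re\sum_pp^{-s}=\log|\zeta(s)|+O(1)$ for $\Re s>1$. It remains to note that $\zeta(1+\sigma)\asymp1/\sigma$, and that $\zeta(1+\sigma+\ii y)\ll1/|y|\ll h$ for $y\in\Omega_h$.
\end{proof}

This gives the $L^2$ estimate from which the recursion starts.

\begin{prop}\label{L2}
With $b$ as in Theorem \ref{MainBound},
\[
\sum_{m\in\mathcal N_h}\frac{z^{\omega(m)}\|g_m\|_2^t}{m^{1+\sigma}}\ll h^{-t/2}(\sigma h)^{-b}.
\]
\end{prop}

\begin{proof}
Fix $v>0$. By Lemma \ref{Primes},
\begin{equation}\label{Euler0}
\sum_{m\in\mathcal N_h}\frac{v^{\omega(m)}}{m^{1+\sigma}}\ll(\sigma h)^{-v},
\end{equation}
and, for $y\in\Omega_h$,
\[
\sum_{m\in\mathcal N_h}\frac{v^{\omega(m)}|\tau(m;y)|^2}{m^{1+\sigma}}=\prod_{p>\e^h}\Big(1+\frac{2v(1+\cos(y\log p))}{p^{1+\sigma}}\Big)\ll(\sigma h)^{-2v}.
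\]
Plancherel's theorem gives $\|g_m\|_2^2\ll\int_{\Omega_h}|\tau(m;y)|^2\dd y$. Hence
\begin{equation}\label{Euler2}
\sum_{m\in\mathcal N_h}\frac{v^{\omega(m)}\|g_m\|_2^2}{m^{1+\sigma}}\ll h^{-1}(\sigma h)^{-2v}.
\end{equation}
If $t\ge2$, then $\|g_m\|_2^{t-2}\ll(2^{\omega(m)}h^{-1/2})^{t-2}$ by \eqref{Submult}, and we apply \eqref{Euler2} with $v=2^{t-2}z=b/2$. If $t<2$, then $z=(b/2)^{t/2}b^{1-t/2}$. In that case we apply H\"older's inequality with exponents $2/t$ and $2/(2-t)$, using \eqref{Euler2} with $v=b/2$ and \eqref{Euler0} with $v=b$.
\end{proof}

We next measure the average effect of one more prime on a high norm. Let $\Lambda$ be the von Mangoldt function, and define the finite measure
\[
\Lambda_\sigma=\sum_{k\ge2}\frac{\Lambda(k)}{k^{1+\sigma}}\,\delta_{\log k}.
\]
Its Fourier transform is $-(\zeta'/\zeta)(1+\sigma+\ii y)$, and its total mass is $Z_\sigma=1/\sigma+O(1)$.

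\begin{prop}\label{OneStep}
Let $q\ge6$ be an even integer. There are constants $0<c_q\le1$ and $C_q$ such that the following holds for $\sigma h\le c_q$. We have $\sigma Z_\sigma\le1+1/q$, and every real Schwartz function $g$ with $\widehat g$ supported in $\Omega_h$ satisfies
\[
\sigma\int\|g+g(\cdot-v)\|_q^q\,\Lambda_\sigma(\dd v)\le4\|g\|_q^q+C_q\,\sigma^{q/2-1}\|g\|_2^q .
\]
\end{prop}

\begin{proof}
The bound on $\sigma Z_\sigma$ holds for small $c_q$, because $\sigma\le c_q/h_0$. Write $M_j=\int|g|^j$. Since $q$ is even, the left side equals
\[
2\sigma Z_\sigma M_q+\sigma\sum_{j=1}^{q-1}\binom qjT_j,\qquad T_j=\int g^{q-j}\,(\Lambda_\sigma*g^j).
\]

\emph{The terms $j=1$ and $j=q-1$.} Here we use the oscillation of $g$. Fix a smooth function $\phi$ that equals $1$ on $\{1/2\le|y|\le2\}$ and is supported in $\{1/4\le|y|\le4\}$. Then $\Lambda_\sigma*g=K*g$, where
\[
\widehat K(y)=-\frac{\zeta'}{\zeta}(1+\sigma+\ii y)\,\phi(hy).
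\]
As $\zeta$ has no zeros in $\Re s\ge1$, the function $\zeta'(s)/\zeta(s)+1/(s-1)$ is holomorphic near the compact set $\{1\le\Re s\le1+1/h_0,\ |\Im s|\le4/h_0\}$. Thus $\widehat K\ll h$ and $\widehat K'\ll h^2$, and both are supported in a set of measure $O(1/h)$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\|K\|_1\ll h^{1/2}\|\widehat K\|_2+h^{-1/2}\|\widehat K'\|_2\ll h .
\]
It follows that $|T_1|\le\|g\|_q^{q-1}\|K*g\|_q\ll hM_q$. The term $T_{q-1}$ equals $T_1$ with $\Lambda_\sigma$ replaced by its reflection, so it obeys the same bound.

\emph{The terms $2\le j\le q-2$.} The Fourier transform of $g^j$ is supported in $[-2q/h,2q/h]$, so $g^j=g^j*\chi_{h/(2q)}$. By Chebyshev's bound, $\Lambda_\sigma$ gives mass $O(1)$ to every unit interval. Since $h\ge h_0$, this implies $\|\Lambda_\sigma*\chi_{h/(2q)}\|_\infty\ll1$. Therefore $|T_j|\ll M_jM_{q-j}$.

H\"older's inequality gives $M_j\le M_2^{(q-j)/(q-2)}M_q^{(j-2)/(q-2)}$, and so
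\[
\sigma|T_j|\ll\big(\sigma^{q/2-1}M_2^{q/2}\big)^{2/(q-2)}M_q^{(q-4)/(q-2)}.
\]
By Young's inequality, these terms contribute at most $M_q+C_q\sigma^{q/2-1}M_2^{q/2}$ in total.

All the other terms contribute $(2\sigma Z_\sigma+O(\sigma h))M_q$. This is at most $3M_q$ once $c_q$ is small enough.
\end{proof}

It remains to integrate over the scales.

\begin{proof}[Proof of Theorem \ref{MainBound}]
Since $a>\max\{z,b-t/2\}$, we can fix an even integer $q\ge\max\{6,t\}$ so large that
\[
z\Big(1+\frac1q\Big)4^{t/q}\le a\qquad\text{and}\qquad a':=b-\frac t2+\frac tq<a .
\]
Define
\[
D(\sigma)=\sum_{m\in\mathcal N_h}\frac{z^{\omega(m)}\|g_m\|_q^t}{m^{1+\sigma}}.
\]
We have $\|g_m\|_q\ll2^{\omega(m)}h^{-1+1/q}$. So the series converges for all $\sigma>0$, and by \eqref{Euler0}
\begin{equation}\label{Initial}
D(\sigma)\ll h^{-t+t/q}\qquad\text{for }c_q\le\sigma h\le1 .
\end{equation}

Now let $\sigma h\le c_q$. Differentiate term by term and write $\log m=\sum_{p\mid m}\log p$. For $p\nmid m$ we have $g_{mp}=g_m+g_m(\cdot-\log p)$. All terms are nonnegative, so we may extend the sum over $p$ to all prime powers. This gives
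\[
-D'(\sigma)\le z\sum_{m\in\mathcal N_h}\frac{z^{\omega(m)}}{m^{1+\sigma}}\int\|g_m+g_m(\cdot-v)\|_q^t\,\Lambda_\sigma(\dd v).
\]
We apply H\"older's inequality, then Proposition \ref{OneStep}, then the subadditivity of $u\mapsto u^{t/q}$. The inner integral is at most
\begin{align*}
&Z_\sigma^{1-t/q}\sigma^{-t/q}\big(4\|g_m\|_q^q+C_q\sigma^{q/2-1}\|g_m\|_2^q\big)^{t/q}\\
&\qquad\le\frac{1+1/q}{\sigma}\Big(4^{t/q}\|g_m\|_q^t+C\sigma^{t/2-t/q}\|g_m\|_2^t\Big).
\end{align*}
Summing over $m$ with Proposition \ref{L2}, we obtain
\[
-\sigma D'(\sigma)\le aD(\sigma)+Ch^{-t+t/q}(\sigma h)^{-a'}.
\]
Equivalently,
\[
-\frac{\dd}{\dd\sigma}\big((\sigma h)^aD(\sigma)\big)\le Ch^{-t+t/q}\,\frac{(\sigma h)^{a-a'}}{\sigma}.
\]
We integrate from $\sigma$ to $c_q/h$. Using $a>a'$ and \eqref{Initial}, we conclude that
\[
D(\sigma)\ll h^{-t+t/q}(\sigma h)^{-a}\qquad\text{for all }0<\sigma\le1/h .
\]
Finally, $g_m=g_m*\chi_{h/2}$, so H\"older's inequality gives $\|g_m\|_\infty\ll h^{-1/q}\|g_m\|_q$. The sum in the theorem is therefore $\ll h^{-t/q}D(\sigma)\ll h^{-t}(\sigma h)^{-a}$.
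\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} {\sc Assiotis, T., and Najnudel, J.} Moments of C$\beta$E field partition function, $\mathsf{Sine}_\beta$ correlations and stochastic zeta. arXiv:2602.08739 (2026).

\bibitem{BTosc} {\sc de la Bret\`eche, R., and Tenenbaum, G.} Oscillations localis\'ees sur les diviseurs. {\em J. Lond. Math. Soc. (2) 85} (2012).

\bibitem{BTtwo} {\sc de la Bret\`eche, R., and Tenenbaum, G.} Two upper bounds for the Erd\H{o}s--Hooley Delta-function. {\em Sci. China Math. 66} (2023).

\bibitem{BTnote} {\sc de la Bret\`eche, R., and Tenenbaum, G.} Note on the mean value of the Erd\H{o}s--Hooley Delta-function. arXiv:2309.03958 (2023).

\bibitem{BTmom} {\sc de la Bret\`eche, R., and Tenenbaum, G.} On moments of the Erd\H{o}s--Hooley Delta-function. Preprint (2025).

\bibitem{EG} {\sc Elboim, D., and Gorodetsky, O.} Multiplicative arithmetic functions and the generalized Ewens measure. {\em Israel J. Math. 262} (2024).

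\bibitem{FGK} {\sc Ford, K., Green, B., and Koukoulopoulos, D.} Equal sums in random sets and the concentration of divisors. {\em Invent. Math. 232} (2023).

\bibitem{FKT} {\sc Ford, K., Koukoulopoulos, D., and Tao, T.} A lower bound on the mean value of the Erd\H{o}s--Hooley Delta function. {\em Proc. Lond. Math. Soc. (3) 129} (2024).

\bibitem{HT82} {\sc Hall, R.~R., and Tenenbaum, G.} On the average and normal orders of Hooley's $\Delta$-function. {\em J. London Math. Soc. (2) 25} (1982).

\bibitem{HT86} {\sc Hall, R.~R., and Tenenbaum, G.} The average orders of Hooley's $\Delta_r$-functions, II. {\em Compositio Math. 60} (1986).

\bibitem{Divisors} {\sc Hall, R.~R., and Tenenbaum, G.} {\em Divisors}. Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

\bibitem{Hooley} {\sc Hooley, C.} On a new technique and its applications to the theory of numbers. {\em Proc. London Math. Soc. (3) 38} (1979).

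\bibitem{KT} {\sc Koukoulopoulos, D., and Tao, T.} An upper bound on the mean value of the Erd\H{o}s--Hooley Delta function. {\em Proc. Lond. Math. Soc. (3) 127} (2023).

\bibitem{MT85} {\sc Maier, H., and Tenenbaum, G.} On the normal concentration of divisors. {\em J. London Math. Soc. (2) 31} (1985).

\bibitem{MT09} {\sc Maier, H., and Tenenbaum, G.} On the normal concentration of divisors, 2. {\em Math. Proc. Cambridge Philos. Soc. 147} (2009).

\bibitem{PS} {\sc Peres, Y., and Schlag, W.} Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. {\em Duke Math. J. 102} (2000).

\bibitem{Ten85} {\sc Tenenbaum, G.} Sur la concentration moyenne des diviseurs. {\em Comment. Math. Helv. 60} (1985).

\bibitem{Ten86} {\sc Tenenbaum, G.} Fonctions $\Delta$ de Hooley et applications. In {\em S\'eminaire de th\'eorie des nombres, Paris 1984--85}, Progr. Math. 63, Birkh\"auser, 1986.

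\bibitem{TenBook} {\sc Tenenbaum, G.} {\em Introduction to analytic and probabilistic number theory}, third ed. American Mathematical Society, 2015.

\bibitem{Vaaler} {\sc Vaaler, J.~D.} Some extremal functions in Fourier analysis. {\em Bull. Amer. Math. Soc. 12} (1985).

\end{thebibliography}
\end{document}
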